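\documentclass[12pt,a4paper,leqno]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newlist{conditions}{enumerate}{1}
\newlist{iconditions}{enumerate}{1}
\newlist{questions}{enumerate}{1}
\setlist[conditions]{label=\normalfont(\alph*)}
\setlist[iconditions]{label=\normalfont(\roman*)}
\setlist[questions]{label=\normalfont(Q\arabic*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SB}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\NF}{\mathfrak{N}}
\newcommand{\MR}{\mathit{MR}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\fr}{\mathrm{free}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
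\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{\bf Algebraic approximation of submanifolds\\ and Real cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which compact smooth submanifolds $M$ of a compact nonsingular real algebraic variety $X$ can be approximated by nonsingular Zariski closed subvarieties. In every dimension and positive codimension, this is possible exactly when the class of $M$ in the Real cobordism of $X$ is algebraic. We prove a similar criterion for approximation by Zariski locally closed subvarieties, and use it to describe the closure of the set of nice continuous rational maps from $X$ into a sphere. It follows that every compact smooth manifold has an algebraic model on which all submanifolds can be approximated by nonsingular subvarieties, and all maps into spheres by continuous rational maps.
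\end{abstract}

\section{Introduction and main results}\label{sec-1}

By a \emph{real algebraic variety} we mean an affine real algebraic variety in the sense of \cite{BCR}. Complex points play an essential role below, so we also work with \emph{$\R$-schemes}, meaning separated schemes of finite type over $\R$. Nonsingular varieties and smooth $\R$-schemes are equidimensional. The group $G$ of order two acts on the complex points of an $\R$-scheme by conjugation, and the words \emph{invariant} and \emph{equivariant} refer to $G$. The topology is the Euclidean one unless the Zariski topology is named. Manifolds have no boundary. By \cite{Hi}, each compact nonsingular real algebraic variety is the real locus of a smooth projective $\R$-scheme.

Let $M$ be a compact smooth submanifold of a nonsingular real algebraic variety $X$. Following \cite{Ku16}, we say that $M$ \emph{admits an algebraic approximation} in $X$ if the inclusion map is a $\CC^\infty$ limit of embeddings whose images are nonsingular Zariski closed subvarieties of $X$. If the images are only required to be nonsingular Zariski locally closed subvarieties, we speak of a \emph{weak algebraic approximation}. The subject goes back to Nash \cite{Na}, and the basic questions are these:
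\begin{questions}
\item Which submanifolds admit an algebraic approximation, and which admit a weak one?
\item Does every submanifold that is isotopic to a nonsingular Zariski closed subvariety admit an algebraic approximation?
\end{questions}

The first half of (Q1) is the problem stated in \cite[Section~3]{Ku16}. The second half governs approximation by continuous rational maps into spheres, cf.\ \cite{Ku14,Ku16}. The analogue of (Q2) for regular maps into spheres was settled in \cite{BK22}.

For either kind of approximation, the unoriented bordism class of $M\hookrightarrow X$ must be algebraic, that is, represented by a regular map from a compact nonsingular variety. For compact $X$, this condition suffices for algebraic approximation of hypersurfaces \cite[Section~12.4]{BCR} and of curves \cite{BK03,BW}. Kucharz \cite{Ku16} found sufficient conditions in the range $2\dim M+3\le\dim X$. Benoist \cite{Be} then proved that the bordism condition suffices whenever $2\dim M<\dim X$, and that it does not suffice in general. In $\R^n$, every compact submanifold admits a weak algebraic approximation by Akbulut and King \cite{AK92}, and an algebraic approximation by Banecki \cite{Ba1}. In \cite{Ba2}, Banecki showed that the bordism condition does not even imply weak approximation, contrary to a conjecture in \cite{KK}. He also introduced invariants based on Real-oriented cohomology theories, among them Landweber's Real cobordism \cite{La}, as a source of further obstructions.

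We answer (Q1) for all compact $X$, and (Q2) for all $X$. The answer is that Real cobordism carries the only obstruction.

Let $MU(k)$ be the Thom space of the tautological bundle on the Grassmannian of $k$-planes in $\C^\infty$. Conjugation acts on it with fixed set $MO(k)$. For a compact $G$-space $K$, the Real cobordism groups that we need are
\[
\MR^c(K)=\varinjlim_N\ [K_+\wedge(\C^N)^+,\,MU(N+c)]_G,
\]
where $(\C^N)^+$ is the one-point compactification and the brackets denote pointed equivariant homotopy classes.

Let $X=V(\R)$, where $V$ is a smooth projective $\R$-scheme of dimension $n$. The action of $G$ on $X$ is trivial. A compact smooth submanifold $M$ of $X$ of codimension $c$ has a Pontryagin--Thom map $X\to MO(c)\subseteq MU(c)$, and hence a class
\[
\mu(M)\in\MR^c(X).
\]
A morphism $\varphi\colon Z\to V$ from a smooth projective $\R$-scheme of dimension $n-c$ has a Gysin class $\varphi_*(1)\in\MR^c(V(\C))$. The restrictions of these classes to $X$ generate a subgroup
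\[
\MR^c_\alg(X)\subseteq\MR^c(X).
\]
This is the image of the algebraic cobordism group $\Omega^c(V)$ of \cite{LM}. For $c\ge1$, we shall see that it does not depend on $V$.

\begin{theorem}\label{th-main}
Let $X$ be a compact nonsingular real algebraic variety. For a compact smooth submanifold $M$ of $X$ of codimension $c\ge1$, the following are equivalent:
\begin{conditions}
\item $M$ admits an algebraic approximation in $X$.
\item $M$ is isotopic to a nonsingular Zariski closed subvariety of $X$.
\item $\mu(M)$ belongs to $\MR^c_\alg(X)$.
\end{conditions}
Conditions {\rm(a)} and {\rm(b)} are also equivalent when $X$ is not compact.
\end{theorem}

In particular, two submanifolds that are cobordant in $X\times[0,1]$ are either both approximable or both not. For Grassmannians, flag varieties and their products, condition~(c) is purely topological.

\begin{corollary}\label{cor-cell}
With $M$ and $X=V(\R)$ as above, assume that $V$ has a filtration by closed subschemes whose successive differences are affine spaces over $\R$. Then $M$ admits an algebraic approximation in $X$ if and only if $\mu(M)$ extends to a class in $\MR^c(V(\C))$.
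\end{corollary}

The groups $\MR^c(X)$ are finitely generated. This yields a form of the Nash--Tognoli theorem that treats all submanifolds at once.

\begin{theorem}\label{th-model}
Every compact smooth manifold is diffeomorphic to a nonsingular real algebraic variety in which every compact smooth submanifold of positive codimension admits an algebraic approximation.
\end{theorem}

The first case beyond Benoist's theorem is $2\dim M=\dim X$. If $X$ is oriented, then $M$ has an integer normal Euler number $e(M)$, whether or not $M$ is orientable.

\begin{theorem}\label{th-middle}
Let $X=V(\R)$ be connected, oriented and of dimension $2c$, where $c\ge2$ is even. For a compact smooth submanifold $M$ of $X$ of dimension $c$, the following are equivalent:
\begin{conditions}
\item $M$ admits an algebraic approximation in $X$.
\item There is a morphism $Z\to V$ from a smooth projective $\R$-scheme of dimension $c$ such that $Z(\R)\to X$ is bordant to $M\hookrightarrow X$, and the intersection number of $Z(\C)$ and $X$ in $V(\C)$ is $\pm e(M)$.
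\end{conditions}
\end{theorem}

\begin{example}
Suppose in addition that $X=\PP^1(\R)\times V'(\R)$, and take $V=\PP^1\times V'$. Then $X$ bounds in $V(\C)$. So $M$ admits an algebraic approximation if and only if its bordism class is algebraic and $e(M)=0$. On $(\SB^1)^{2c}$ and on $\PP^1(\R)\times\PP^{2c-1}(\R)$ all bordism classes are algebraic, and the criterion is just $e(M)=0$. Benoist \cite{Be} showed that the second variety contains nonapproximable submanifolds when $c$ is a power of~$2$.
\end{example}

To treat weak approximation we need one more group. For an open subset $U$ of $X$, let $\MR^c_\fr(X;U)$ consist of the classes represented by maps $X_+\wedge(\C^N)^+\to MU(N+c)$ for which the preimage of the zero section lies in $U\times(\C^N\setminus\R^N)$. It is a subgroup of $\MR^c(X)$, since sums and inverses are formed in a real coordinate of $\C^N$. It depends only on the topology of the pair $(X,U)$.

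\begin{theorem}\label{th-weak}
Let $X$ be a compact nonsingular real algebraic variety. For a compact smooth submanifold $M$ of $X$ of codimension $c\ge1$, the following are equivalent:
\begin{conditions}
\item $M$ admits a weak algebraic approximation in $X$.
\item $\mu(M)$ belongs to $\MR^c_\alg(X)+\MR^c_\fr(X;X\setminus M)$.
\end{conditions}
\end{theorem}

If $X\setminus M$ is replaced by $X$ in (b), one obtains the classical bordism condition, by Lemma~\ref{lem-fixed} below. The same lemma shows that $\MR^c_\fr(X;X)=0$ when $\dim X<2c$. Thus Theorem~\ref{th-main} contains Benoist's theorem.

A continuous map $h\colon X\to\SB^p$ into the unit sphere is a \emph{nice continuous rational map} if it is regular off a nowhere dense Zariski closed set whose image under $h$ is not all of $\SB^p$. These maps form a subset $\RC_0(X,\SB^p)$ of the space $\CC(X,\SB^p)$ of continuous maps, with the compact-open topology. Its closure was described in \cite{Ku16} for $\dim X+3\le2p$. Let $\theta_p\in\MR^p(\SB^p)$ be the class $\mu$ of a point. Denote by $\GC(X,\SB^p)$ the set of continuous maps $h\colon X\to\SB^p$ such that
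\[
h^*(\theta_p)\in\MR^p_\alg(X)+\MR^p_\fr(X;X\setminus h^{-1}(y))\quad\text{for some }y\in\SB^p.
\]

\begin{theorem}\label{th-nice}
Let $X$ be a compact nonsingular real algebraic variety and let $p\ge1$. Then $\GC(X,\SB^p)$ is open in $\CC(X,\SB^p)$, and $\RC_0(X,\SB^p)$ is a dense subset of it. Hence the two sets have the same closure and meet the same homotopy classes.
\end{theorem}

\begin{corollary}\label{cor-nice}
Every compact smooth manifold is diffeomorphic to a nonsingular real algebraic variety $X$ such that $\RC_0(X,\SB^p)$ is dense in $\CC(X,\SB^p)$ for all $p\ge1$.
\end{corollary}

The proofs rest on an observation of Akbulut and King \cite[Theorem~8]{AK92}. On a compact set of complex points that lies over real points with finite fibers, every continuous function is a limit of polynomials. In Section~\ref{sec-2} we write a cobordism as a system of equations in $z$ and $\bar z$, and use this observation to remove the variables $\bar z_j$ one at a time. In Section~\ref{sec-3} the resulting cobordism is placed in a scheme that is finite over a neighborhood of $X$. Its ends become divisors, which can be approximated as in the classical case of hypersurfaces. The use of finite morphisms to represent cobordism classes has a motivic parallel in \cite{EHKSY}, on which we do not rely. The results stated above are deduced in Section~\ref{sec-4}.

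\section{Polynomial presentations of cobordism classes}\label{sec-2}

We first fix the topological notation. A \emph{Real vector bundle} on a $G$-space is a complex vector bundle with an antilinear involution covering the action. The theory $\MR^*$ is multiplicative, and Real vector bundles have Thom classes in it \cite{Ar,HK}. It therefore has Euler classes and Gysin maps, which satisfy functoriality, the projection formula and transverse base change.

Let $B$ and $Y$ be smooth $\R$-schemes, let $K\subseteq B(\C)$ be compact and invariant, and let $\YY\subseteq Y(\C)$ be open and invariant. Let $\psi\colon\YY\to B(\C)$ be a continuous equivariant map and $L$ a Real vector bundle on $\YY$. Suppose that $\sigma$ is a continuous equivariant section of $L$ over $\psi^{-1}(K)$ with compact zero set. Pushing forward the Euler class of $L$, localized on this zero set, gives a class
\[
\langle\psi,\sigma\rangle\in\MR^{\dim B-\dim Y+\operatorname{rank}L}(K).
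\]
It depends only on the data near the zero set. It is unchanged by deformations of $\psi$ and $\sigma$ whose total zero set is compact. If $\psi$ and $\sigma$ are holomorphic and $\sigma$ is transverse to zero, it is the restriction to $K$ of the Gysin class of $\sigma^{-1}(0)\to B(\C)$.

If a complex square matrix $P$ has no eigenvalue with real part $1/2$, let $\Pi(P)$ be its spectral projector for the eigenvalues with real part greater than $1/2$. The map $\Pi$ is holomorphic and equivariant. A \emph{presentation} of codimension $c$ over a compact $G$-space $K$ is a triple $(O,P,v)$ of the following kind. The set $O\subseteq K\times\C^N$ is open and invariant. The maps $P\colon O\to M_m(\C)$ and $v\colon O\to\C^m$ are continuous and equivariant, $\Pi(P)$ is defined and has rank $N+c$, and the \emph{zero set} $\{\Pi(P)v=0\}$ is compact.

The section $\Pi(P)v$ of the Real bundle $\operatorname{im}\Pi(P)$ gives a collapse map to $MU(N+c)$, and so a class in $\MR^c(K)$. The class is unchanged by three operations: shrinking $O$ around the zero set, enlarging $P$ and $v$ by zeros, and passing to $(P\oplus1,v\oplus z')$ with a new variable $z'$. Conversely, a map to $MU(N+c)$ gives a presentation on the complement of the preimage of the base point, with $P$ an orthogonal projector. So every class has a presentation. Moreover, two presentations of the same class become, after the three operations, the ends of a presentation over $K\times[0,1]$. To see this, deform $P$ linearly to $\Pi(P)$ and then to the orthogonal projector with the same image, having first deformed $v$ to $\Pi(P)v$. After rescaling $v$, one can use a homotopy between the collapse maps.

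Call $(B,K)$ an \emph{admissible pair} if $B$ is a smooth affine $\R$-scheme, $K\subseteq B(\C)$ is compact and invariant, and $\OO(B)\otimes_\R\C$ has dense image in $\CC(K,\C)$. By the Stone--Weierstrass theorem, this holds if $K\subseteq B(\R)$. It also holds for $B=\A^2$ and the disc
\[
D=\{(z,\bar z)\mid |z|\le R\}.
\]
Products of admissible pairs are admissible. The next lemma is a form of \cite[Theorem~8]{AK92}.

\begin{lemma}\label{lem-SW}
Let $(B,K)$ be an admissible pair, $h\in\OO(B)$, and $\psi\colon W\to B$ a morphism from an affine $\R$-scheme. Let $C\subseteq\psi^{-1}(K)$ be a compact invariant set with finite fibers over $K\cap\{h\ne0\}$. If $f\colon C\to\C$ is continuous and equivariant and $|f|<\varepsilon$ on $C\cap\{h=0\}$, where $\varepsilon>0$, then there is $g\in\OO(W)$ with $|f-hg|<\varepsilon$ on $C$.
\end{lemma}

\begin{proof}
For each $x\in K$ there is $g_x\in\OO(W)\otimes\C$ with $|f-hg_x|<\varepsilon$ on the fiber of $C$ over $x$. Indeed, we can interpolate if $h(x)\ne0$, and take $g_x=0$ otherwise. By compactness the inequality holds over a neighborhood of $x$. Combine finitely many $g_x$ by a partition of unity on $K$, and approximate the members of the partition by elements of $\OO(B)\otimes\C$. Finally, average the result with its conjugate.
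\end{proof}

We record two consequences of the case $h=1$. First, $C$ is polynomially convex in $W(\C)$, since a point of its hull defines a character of $\CC(C,\C)$. Second, every Zariski open neighborhood of $C$ contains an affine one. For if $f_1,\dots,f_k\in\OO(W)$ have no common zero on $C$ and the $a_i\in\OO(W)$ approximate $\bar f_i/\sum_j|f_j|^2$, then $\sum a_if_i$ has no zero on $C$. In particular we may \emph{shrink} $B$, that is, replace it by an affine open subscheme containing $K$ inside any given Zariski neighborhood of $K$.

Polynomial data define a scheme as follows. Let $Y$ be a smooth affine $\R$-scheme, let $P\in M_m(\OO(Y))$ and $v\in\OO(Y)^m$, and fix a rank $\rho$. Consider the scheme of pairs $(y,q)$, where $q$ is an idempotent matrix of rank $\rho$ commuting with $P(y)$. Let $T$ be its open subscheme on which the projection to $Y$ is \'etale. Wherever $\Pi(P(y))$ is defined and has rank $\rho$, the point $(y,\Pi(P(y)))$ lies in $T$. Indeed, the projection has a holomorphic section through this point, and it is unramified there because $P(y)$ has disjoint spectra on $\operatorname{im}q$ and $\ker q$. We identify the set of such $y$ with an open subset of $T(\C)$. Let
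\[
Z(P,v)\subseteq T
\]
be the zero scheme of the section $qv$ of the bundle $\operatorname{im}q$.

\begin{lemma}\label{lem-generic}
Let $h\in\OO(Y)$, and let $Y\to B_0$ be a smooth morphism of smooth $\R$-schemes of relative dimension at most $\rho$. There is a finite-dimensional real subspace $E\subseteq\OO(Y)^m$ with the following property. For general $r\in E$, over $\{h\ne0\}$ the section $q(v+hr)$ is transverse to zero and $Z(P,v+hr)$ is quasi-finite over $B_0$.
\end{lemma}

\begin{proof}
Put $k=\dim B_0+1$, and choose $E$ so that $E\otimes\C$ takes arbitrary values at any $k$ distinct points of $Y(\C)$. Transversality follows from Bertini's theorem.

Consider the $k$-tuples of points of $T\cap\{h\ne0\}$ with distinct images in $Y$ and a common image in $B_0$. They form a variety of dimension at most $\dim B_0+k\rho$. The vanishing of $q(v+hr)$ at such a tuple imposes $k\rho$ independent affine linear conditions on $r$. So for general $r$, the tuples lying in $Z(P,v+hr)$ form a set of dimension at most $\dim B_0$. A curve in a fiber over $B_0$ would give a set of dimension $k>\dim B_0$.
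\end{proof}

Here \emph{general} means outside a proper algebraic subset, so $r$ can be taken arbitrarily small. A presentation over an admissible pair $(B,K)$ is \emph{polynomial} if the entries of $P$ and $v$ belong to $\OO(B\times\A^N)$.

\begin{proposition}\label{prop-elim}
Let $(B,K)$ be an admissible pair and $h\in\OO(B)$. Let $(O,P,v)$ be a presentation of codimension $c\ge1$ over $K$, in variables $z\in\C^N$, and let $S_0$ be the part of its zero set where $h=0$. Assume that $S_0$ has finite fibers over $K$, and that $(P,v)$ agrees on $O\cap\{h=0\}$ with polynomial data $(P^0,v^0)$. Then the same class has a polynomial presentation $(O',P',v')$, in variables $(z,w)\in\C^{2N}$, with these properties:
\begin{iconditions}
\item $O'$ projects into $O$;
\item $(P',v')\equiv(P^0\oplus I_N,\,v^0\oplus(w-g))$ modulo $h$, for some $g\in\OO(B\times\A^N)^N$;
\item the part of the new zero set where $h=0$ is the graph of $g$ over $S_0$.
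\end{iconditions}
\end{proposition}

\begin{proof}
Replace $O$ by a relatively compact invariant neighborhood of the zero set. For $R$ large, setting $w=\bar z$ identifies $\overline O$ with a subset of $K\times D^N$. By Lemma~\ref{lem-SW}, there are polynomial data $(\tilde P,\tilde v)$ on $B\times\A^{2N}$, congruent to $(P^0,v^0)$ modulo $h$, that are arbitrarily close to $(P,v)$ on this subset. Put
\[
O'=\{(x,z,w)\mid (x,z)\in O,\ |w_i-\bar z_i|<\eta\text{ for all }i\}.
\]
If the approximation is close and $\eta>0$ is small, then $\Pi(\tilde P)$ is defined and has rank $N+c$ on $\overline{O'}$. Also, the system
\[
\Pi(\tilde P)\tilde v=0,\qquad w_i-\bar z_i=0\quad(1\le i\le N)
\]
has no solution on $\partial O'$ and presents the given class.

We replace the functions $\bar z_j$ by polynomials in turn. Suppose that the system
\[
\Pi(\tilde P)\tilde v=0,\qquad w_i-g_i-hr_i=0\quad(i<j),\qquad w_i-\bar z_i=0\quad(i\ge j)
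\]
has no solution on $\partial O'$ and presents the given class. Here $r_i\in\OO(B\times\A^{2N})$, $g_i\in\OO(B\times\A^N)$, and $|g_i-\bar z_i|<\eta$ on $S_0$.

Let $B_j=B\times\A^{2(N-j)}$, with coordinates $z_i,w_i$ for $i>j$. The projection to $B_j$ has relative dimension $2j$. The first two groups of equations are polynomial data of rank
\[
N+c+j-1\ge2j.
\]
This inequality is where $c\ge1$ is used. By Lemma~\ref{lem-generic}, after adding small multiples of $h$ to these equations, their zero scheme is quasi-finite over $B_j$ where $h\ne0$.

Let $C\subseteq\overline{O'}$ be the set of solutions of all the equations except $w_j-\bar z_j=0$. It is compact and lies over $K\times D^{N-j}$, with finite fibers where $h\neq 0$. Choose $\varepsilon\in(0,\eta]$ such that $|w_j-\bar z_j|\ge\varepsilon$ on $C\cap\partial O'$. Lemma~\ref{lem-SW}, applied to $S_0$, gives $g_j\in\OO(B\times\A^N)$ with $|g_j-\bar z_j|<\varepsilon$ on $S_0$. The set $C\cap\{h=0\}$ projects into $S_0$. Hence Lemma~\ref{lem-SW}, applied to $C$ over $(B_j,K\times D^{N-j})$, gives $r_j$ with
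\[
|g_j+hr_j-\bar z_j|<\varepsilon\quad\text{on }C.
\]
The linear homotopy from $\bar z_j$ to $g_j+hr_j$ creates no solution on $\partial O'$, so it preserves the class. This completes the inductive step.

After $N$ steps the system is polynomial and satisfies (i) and (ii). It satisfies (iii) because the graph of $g$ over $S_0$ lies in $O'$.
\end{proof}

\section{Approximation by finite morphisms}\label{sec-3}

In this section $(B,K)$ is an admissible pair. A \emph{germ} of codimension $c$ over $(B,K)$ is a triple $(Z,\varphi,S)$. Here $\varphi\colon Z\to B$ is a quasi-finite morphism from an affine $\R$-scheme, $S$ is a compact, invariant, relatively open subset of $\varphi^{-1}(K)$, and $Z$ is smooth of dimension $\dim B-c$ along $S$. The Gysin construction on a neighborhood of $S$ gives the \emph{class} of the germ in $\MR^c(K)$.

The germ is \emph{complete} if $\varphi$ is a finite morphism to a Zariski open neighborhood of $K$ and $S=\varphi^{-1}(K)$. Let
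\[
A^c(B,K)\subseteq\MR^c(K)
\]
be the subgroup generated by the classes of complete germs. By taking disjoint unions, we can write each of its elements as a difference of two such classes. We can always make $Z$ smooth by passing to an affine neighborhood of $S$. For a complete germ this is done by shrinking $B$.

Every germ has a polynomial presentation. With $Z$ smooth, embed it as a closed subscheme of $B\times\A^N$ over $B$, and let the entries of $v$ generate its ideal. The differential $dv$ identifies the normal bundle of $Z$ with a subbundle of a trivial bundle. Choose a polynomial matrix $P$ whose restriction to $Z$ is a projector onto this subbundle. Then $Z$ is an open and closed subscheme of $Z(P,v)$, and $qv$ is transverse to zero along it. On a small neighborhood of $S$, the data $(P,v)$ present the class of the germ. We call this a \emph{standard presentation}. The three operations of Section~\ref{sec-2} preserve these properties. Conversely, presentations give rise to germs.

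\begin{lemma}\label{lem-realize}
Let $(O,P,v)$ be a presentation of codimension $c\ge1$ over $K$, and let $B\to B_0$ be a smooth morphism of smooth $\R$-schemes of relative dimension at most $c$. The class of the presentation is the class of a germ $(Z,\varphi,S)$ such that $Z$ is quasi-finite over $B_0$ and $S$ maps equivariantly to $O$ over $K$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop-elim} and then Lemma~\ref{lem-generic}, both with $h=1$. Take for $Z$ an affine neighborhood of the zero set in the resulting zero scheme.
\end{proof}

\begin{lemma}\label{lem-divisor}
Let $\psi\colon Y\to B$ be a quasi-finite morphism from a reduced equidimensional $\R$-scheme. Let $D_0$ and $D_1$ be effective Cartier divisors on $Y$ that are finite over $B$, and put $L=\OO_Y(D_0-D_1)$. Let $\sigma$ be a continuous equivariant section of $L$ over $\psi^{-1}(K)$ that equals the canonical rational section $1$ outside a compact set. Assume that $Y$ is smooth along the zero set $S$ of $\sigma$.

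Then $Y$ is open in a finite $B$-scheme $W$ to which $L$ extends, and the following hold, where $W_K\subseteq W(\C)$ is the preimage of $K$.
\begin{iconditions}
\item $\langle\psi,\sigma\rangle$ is the class of a complete germ.
\item Suppose that near $S$ the section $\sigma$ extends to an equivariant holomorphic section transverse to zero. Then there are sections $\sigma_\nu\in H^0(W,L)$ converging uniformly near $W_K$ to a holomorphic section $\tau$. Near $S$ the section $\tau$ is a unit multiple of $\sigma$, and it has no zero on $W_K\setminus S$.
\end{iconditions}
\end{lemma}

\begin{proof}
By Zariski's main theorem, $Y$ is open in a reduced scheme $W$ that is finite over $B$. The divisors $D_i$ are finite over $B$, hence closed in $W$. As they lie in $Y$, they are Cartier divisors on $W$. This extends $L$, and $\sigma$ extends by $1$ to the compact set $W_K$, with no new zeros. Lemma~\ref{lem-SW} applies to $W_K$ with $h=1$.

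(i) The scheme $W$ is affine, so $L$ is globally generated. Write $\sigma$ as a combination of generators with continuous equivariant coefficients, and approximate the coefficients. This gives $\sigma'\in H^0(W,L)$ close to $\sigma$ on $W_K$. By Bertini's theorem we may assume that $\sigma'$ is transverse to zero on the smooth locus of $Y$. Its zeros on $W_K$ are close to $S$. Its zero scheme therefore defines a complete germ, and the linear homotopy from $\sigma$ to $\sigma'$ shows that the class is $\langle\psi,\sigma\rangle$.

(ii) The set $W_K$ is polynomially convex, so it has arbitrarily small invariant Stein neighborhoods. Since $\sigma$ has no zero on $W_K\setminus S$, the zeros of its holomorphic extension near $S$ form a closed analytic Cartier divisor $\Delta$ in a sufficiently small such neighborhood. Then $\sigma$ is a continuous nowhere vanishing section of $L(-\Delta)$ over $W_K$.

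By Cartan's Theorem~A, finitely many holomorphic sections generate $L(-\Delta)$ along $W_K$. Approximating coefficients as in (i) and averaging over $G$, we obtain an equivariant holomorphic section $\tau$ of $L(-\Delta)$ with no zero on $W_K$. As a section of $L$, it has divisor $\Delta$ near $W_K$. The bundle $L$ is a direct summand of a trivial algebraic bundle. So the Oka--Weil theorem, followed by averaging, provides the sections $\sigma_\nu$.
\end{proof}

The following theorem is the main step.

\begin{theorem}\label{th-germ}
Let $(Z,\varphi,S)$ be a germ of codimension $c\ge1$ whose class belongs to $A^c(B,K)$. Then there are an invariant open neighborhood $\NN$ of $S$ in $Z(\C)$, complete germs $(Z_\nu,\varphi_\nu,S_\nu)$, and equivariant holomorphic open embeddings $j_\nu\colon\NN\to Z_\nu(\C)$ such that:
\begin{iconditions}
\item $\varphi_\nu\circ j_\nu$ converges uniformly to $\varphi$ on $\NN$;
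\item for each neighborhood $\NN'$ of $S$ in $\NN$, we have $S_\nu\subseteq j_\nu(\NN')$ for large $\nu$.
\end{iconditions}
In particular, for large $\nu$ these germs have the same class as $(Z,\varphi,S)$.
\end{theorem}

\begin{proof}
We may assume that $Z$ is smooth. After shrinking $B$, write the class of the germ as the class of $D_0$ minus that of $D_1$, where the $D_i$ are smooth and finite over $B$. The germs defined by
\[
Z^0=D_0\quad\text{and}\quad Z^1=Z\sqcup D_1
\]
then have the same class. So they have standard presentations $(P_0,v_0)$ and $(P_1,v_1)$ that are the ends of a presentation over $K\times[0,1]$. Let $u$ be the coordinate on $\A^1$. Apply Proposition~\ref{prop-elim} over $(B\times\A^1,K\times[0,1])$, with
\[
h=u(1-u),\qquad (P^0,v^0)=(1-u)(P_0,v_0)+u(P_1,v_1).
\]
We obtain a polynomial presentation $(O',P',v')$ of rank $2N+c$. The projection from $B\times\A^1\times\A^{2N}$ to $B$ has relative dimension $2N+1\le2N+c$. By Lemma~\ref{lem-generic}, we may therefore assume that, where $h\ne0$, the section $qv'$ is transverse to zero and $Z(P',v')$ is quasi-finite over $B$. This change does not affect properties (ii) and (iii) of Proposition~\ref{prop-elim}.

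Let $Y\subseteq Z(P',v')$ be the open subscheme on which $qv'$ is transverse to zero and the projection $\psi$ to $B$ is quasi-finite. By property (ii), the graph of $g$ embeds $Z^i$ as an open and closed subscheme of the fiber $Z(P',v')\cap\{u=i\}$. Along it, the restriction of $qv'$ to $\{u=i\}$ is transverse to zero. Near a point of $Z^i$, a fiber of $\psi$ consists of points of $Z^i$ and points with $h\ne0$, so it is finite. Hence $Z^i\subseteq Y$, and $u$ is smooth along $Z^i$. In particular $D_0$ and $D_1$ are Cartier divisors on $Y$.

Let $\Lambda\subseteq Y(\C)$ be the zero set of the presentation. It is a compact open subset of $\psi^{-1}(K)\cap u^{-1}([0,1])$. By property (iii), its part with $u=0$ is the preimage of $K$ in $D_0$. Its part with $u=1$ is the union of $S$ and the preimage of $K$ in $D_1$. Choose an invariant continuous function $\chi\colon\psi^{-1}(K)\to[0,1]$ that equals $1$ near $\Lambda$, with compact support meeting $u^{-1}([0,1])$ only in $\Lambda$. Put
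\[
\sigma=1-\chi/u,
\]
with $\sigma=1$ outside the support of $\chi$. Near $\Lambda$ this is the rational function $(u-1)/u$, whose divisor there is $Z+D_1-D_0$. Off $\Lambda$ it is finite and nonzero, because $u\notin[0,1]$ on the rest of the support of $\chi$. Thus $\sigma$ is a continuous equivariant section of $\OO_Y(D_0-D_1)$ with zero set $S$, and near $S$ it is holomorphic with divisor $Z$.

Take $W$ and $\sigma_\nu$ from Lemma~\ref{lem-divisor}(ii). Let $Z_\nu\subseteq W$ be the zero scheme of $\sigma_\nu$, which is finite over $B$. On an affine neighborhood of $S$ in $Y$ there is a real regular vector field $\xi$ with $\xi(u)=1$. Its complex flow identifies a neighborhood of $S$ in $Y(\C)$, equivariantly, with $\NN\times\{|u-1|<\delta\}$. Take $\NN$ and $\delta$ small. By Rouch\'e's theorem, for large $\nu$ the scheme $Z_\nu$ meets this neighborhood in the reduced graph of a holomorphic function on $\NN$, and these functions tend uniformly to $1$. The graphs define $j_\nu$ and give (i). The zeros of $\sigma_\nu$ on $W_K$ accumulate only on $S$. This gives (ii), and shows that $Z_\nu$ defines a complete germ.
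\end{proof}

It remains to show that projective morphisms give no more classes than finite ones. For this we need an admissible pair representing the Riemann sphere. Put
\[
Q=\{(t,a,b)\in\A^3\mid ab=t(1-t)\},\qquad
\Sigma=\{(t,a,b)\in Q(\C)\mid t\in[0,1],\ b=\bar a\}.
\]
The pair $(Q,\Sigma)$ is admissible. The morphism
\[
\zeta=[t:a]=[b:1-t]\colon Q\to\PP^1
\]
is smooth, and its fibers are affine lines. It restricts to an equivariant diffeomorphism $\Sigma\to\PP^1(\C)$. Through this diffeomorphism we have the Gysin map
\[
\pi_*\colon\MR^{c+1}(K\times\Sigma)\to\MR^c(K).
\]

\begin{lemma}\label{lem-P1}
If $c\ge1$, then $\pi_*$ maps $A^{c+1}(B\times Q,K\times\Sigma)$ into $A^c(B,K)$.
\end{lemma}

\begin{proof}
\emph{Step 1: an equation for $\Sigma$.}
Let $\widehat Q$ be the blowup of the $(t,a)$-plane at $(0,0)$ and $(1,0)$, with exceptional curves $E_0$ and $E_1$. Then $Q$ is the complement in $\widehat Q$ of the strict transform of $\{a=0\}$. The curve $E_i$ meets $Q$ in the line $\ell_i=\{t=i,\ a=0\}$, and $\ell_i$ meets $\Sigma$. Let $\chi\colon\C^2\to[0,1]$ be smooth, invariant, compactly supported and equal to $1$ near the closed unit ball. Put
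\[
\sigma=1-\frac{\chi(t,a)\,\bar t}{|t|^2+|a|^2}.
\]
Off $E_0\cup E_1$, this function vanishes exactly on $\Sigma$.

On $Q\setminus\ell_1$ we have coordinates $(\lambda,a)$ with $t=\lambda a$, and $E_0$ is given by $a=0$. Near $\ell_1$ we have coordinates $(a,b)$, and $E_1$ is given by $a=0$. Where $\chi=1$, we have respectively
\[
a\sigma=a-\frac{\bar\lambda}{1+|\lambda|^2},\qquad\qquad
\frac{\sigma}{a}=\frac{\bar a-b\,\bar t/t}{|t|^2+|a|^2}.
\]
At the point of $E_0$ outside $Q$, the function $t\sigma$ is continuous with value $-1$. The same is true of $\sigma/(1-t)$ at the point of $E_1$ outside $Q$. So $\sigma$ is a continuous equivariant section of $\OO(E_0-E_1)$ with zero set $\Sigma$.

The two formulas also show that $\sigma$ is smooth near $\Sigma$, and that along $\Sigma$ its differential maps $\ker d\zeta$ isomorphically and complex linearly onto $\OO(E_0-E_1)$. Hence the localized Euler class of $\sigma$ is the Thom class of the normal bundle $\ker d\zeta$ of $\Sigma$. This is the Gysin class of $\PP^1(\C)\cong\Sigma\hookrightarrow Q(\C)$.

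\emph{Step 2: choice of a representative.}
Let $\alpha\in A^{c+1}(B\times Q,K\times\Sigma)$. Since $2\le c+1$, Lemma~\ref{lem-realize} represents $\alpha$ by a germ that is quasi-finite over $B$. Apply Theorem~\ref{th-germ} to it. For large $\nu$, the morphism $Z_\nu\to B$ is quasi-finite along $S_\nu$. Indeed, each point of the compact set of the original germ is the center of a ball in $\NN$ whose boundary misses the fiber over $B$ through the center. The boundary then also misses the fibers of the approximating maps through points near the center, and a compact analytic subset of a ball is finite.

So $\alpha$ is the class of a complete germ $(Y,\varphi,S)$, with $Y$ smooth and $Y\to B$ quasi-finite along $S$. View $Q$ as the variety of idempotent matrices $\left(\begin{smallmatrix}t&a\\ b&1-t\end{smallmatrix}\right)$. Conjugation by real rotations preserves $\Sigma$, and distinct small rotations move $\ell_i$ to disjoint lines. After composing $\varphi$ with such a rotation, we may assume that no component of $Y$ maps into $B\times\ell_0$ or $B\times\ell_1$.

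By Zariski's main theorem, $Y$ is a dense open subscheme of a reduced scheme $\widehat Y$ that is finite over $B\times\widehat Q$. As the germ is complete, the preimage of $K\times\Sigma$ in $\widehat Y(\C)$ is still $S$. Let $\psi\colon\widehat Y\to B$ be the projection. The curve $E_i$ pulls back to a Cartier divisor $D_i$ on $\widehat Y$, which is proper over $B$. A curve in a fiber of $D_i$ over a point of $K$ would surject onto $E_i$ and hence meet $S$, which is impossible. After shrinking $B$, the $D_i$ are therefore finite over $B$. Then $\widehat Y\to B\times\A^2$ is proper and quasi-finite, so $\widehat Y$ is affine. Note that $\dim\widehat Y=\dim B+1-c\le\dim B$. Pulling $\sigma$ back to $\widehat Y$, we get from Step~1 and the projection formula
\[
\langle\psi,\sigma\rangle=\pi_*(\alpha).
\]

\emph{Step 3: making $\psi$ quasi-finite.}
Put $n=\dim B$, embed $B$ in $\A^r$, and choose an algebraic subbundle $F$ of $B\times\A^r$ complementary to the tangent bundle. The map $F\to\A^r$, $(x,f)\mapsto x+f$, is \'etale on a Zariski neighborhood $F^\circ$ of the zero section. Let $e\colon\widehat Y\to\A^r$ be a morphism whose components lie in the ideal of $D_0+D_1$. Consider
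\[
\{(y,x,f)\in\widehat Y\times F^\circ\mid\psi(y)+e(y)=x+f\}.
\]
This scheme is \'etale over $\widehat Y$, and it has the section $f=0$ over $D_0\cup D_1$. Remove the other points over $D_0\cup D_1$, which form a closed set, and call the result $Y_e$. Let $\psi_e\colon Y_e\to B$ be the projection to $x$. The $D_i$ are Cartier divisors on $Y_e$ and remain finite over $B$.

Put $k=n+1$. Take $e$ general in a finite-dimensional real space whose complexification takes arbitrary values at any $k$ distinct points off $D_0\cup D_1$. The tuples $(y_1,\dots,y_k,x,f_1,\dots,f_k)$, with such points $y_i$ and with $(x,f_i)\in F^\circ$, form a variety of dimension at most $kn+n+k(r-n)=n+kr$. The equations $\psi(y_i)+e(y_i)=x+f_i$ impose $kr$ independent conditions on $e$. As in Lemma~\ref{lem-generic}, it follows that $\psi_e$ is quasi-finite.

The points of $\widehat Y(\C)$ over $K\times\operatorname{supp}\chi$ form a compact set. Let $\YY$ be a relatively compact invariant open neighborhood of it. For small $e$, the solution $(x,f)$ near $(\psi(y),0)$ identifies $\YY$ with an open subset of $Y_e(\C)$, on which $\psi_e$ is close to $\psi$. In particular, no point of $\partial\YY$ over $\operatorname{supp}\chi$ is sent into $K$ by $\psi_{se}$, for $s\in[0,1]$. So the section $\sigma$ on $\YY\cap\psi_e^{-1}(K)$ extends by $1$ to $\psi_e^{-1}(K)$. Its zeros are near $S$, hence are smooth points, and
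\[
\langle\psi_e,\sigma\rangle=\langle\psi,\sigma\rangle=\pi_*(\alpha).
\]
Lemma~\ref{lem-divisor}(i) completes the proof.
\end{proof}

\begin{proposition}\label{prop-proj}
Let $\varphi\colon Z\to B$ be a projective morphism from a smooth $\R$-scheme of dimension $\dim B-c$, where $c\ge1$. Then $\varphi_*(1)|_K$ belongs to $A^c(B,K)$.
\end{proposition}

\begin{proof}
Embed $Z$ in $B\times\PP^m$ with $m\ge2$. Let $\beta\in\MR^0(\PP^m(\C))$ be the pushforward of the Euler class of $\OO(1,1)$ on $\PP^m\times\PP^1$. Take $k$ general real pencils of hyperplanes $H_i(\tau)$, $\tau\in\PP^1$. By Bertini's theorem,
\[
Z_k=\{(y,\tau_1,\dots,\tau_k)\in Z\times(\PP^1)^k\mid y\in H_i(\tau_i)\text{ for all }i\}
\]
is a transverse intersection. The Gysin class of $Z_k\to B$ is $\varphi_*(\beta^k|_Z)$.

Put $k_0=2m-1$ and let $k\ge k_0$. The lines in $\PP^m$ form a variety of dimension $2m-2$, so no line meets the base loci of all $k$ pencils. A line contained in $H_i(\tau_i)$ meets the base locus of the $i$th pencil. Hence $\bigcap_iH_i(\tau_i)$ never has more than one point, and $Z_k$ is finite over $B\times(\PP^1)^k$. Its base change by $\zeta^k\colon Q^k\to(\PP^1)^k$ is a complete germ of codimension $c+k$ over $(B\times Q^k,K\times\Sigma^k)$. Applying Lemma~\ref{lem-P1} $k$ times, we obtain
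\[
\varphi_*(\beta^k|_Z)|_K\in A^c(B,K)\quad\text{for }k\ge k_0.
\]

The class $\beta$ can be computed from any real pencil, and it restricts to $1$ off the base locus. So it restricts to $1$ on each of the $m+1$ standard charts of $\PP^m(\C)$, and therefore $(1-\beta^{k_0})^{m+1}=0$. Thus $1$ is an integer combination of powers $\beta^k$ with $k\ge k_0$, which proves the proposition.
\end{proof}

\section{Approximation of submanifolds and of maps into spheres}\label{sec-4}

Let $X=V(\R)$, with $V$ smooth and projective of dimension $n$. Let $B\subseteq V$ be the complement of a quadric without real points. Then $(B,X)$ is an admissible pair, and
\begin{equation}\label{eq-alg}
\MR^c_\alg(X)=A^c(B,X)\quad\text{for }c\ge1.
\end{equation}
One inclusion is Proposition~\ref{prop-proj}. For the other, resolution of singularities extends a smooth scheme that is finite over a Zariski neighborhood of $X$ to a smooth projective scheme over $V$, with no new points over that neighborhood. The right-hand side of \eqref{eq-alg} depends only on a Zariski neighborhood of $X$, so $\MR^c_\alg(X)$ is independent of $V$.

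\begin{lemma}\label{lem-subm}
Let $M$ be a compact smooth submanifold of $X$ of codimension $c\ge1$. Let $(Z',\varphi',S')$ be a germ of codimension $c$ over $(B,X)$, possibly empty, with class $\gamma$. Assume that $S'$ has no real point, that $\varphi'(S')\cap M=\varnothing$, and that $\mu(M)+\gamma\in\MR^c_\alg(X)$. Then $M$ admits a weak algebraic approximation in $X$. If $S'=\varnothing$, it admits an algebraic approximation.
\end{lemma}

\begin{proof}
Pull the normal bundle of $M$ back to a tubular neighborhood, and embed it in a trivial bundle. Let $P$ be a smooth real projector onto it and $v$ its tautological section. Then $(P,v)$ is a presentation of $\mu(M)$ with $N=0$. Approximate $P$ and $v$ in the $\CC^\infty$ topology by real polynomials. An affine open subscheme of the resulting zero scheme gives a germ $(Z,\varphi,S)$ of class $\mu(M)$. The set $S$ is a union of components of $Z(\R)$, and $\varphi$ embeds a neighborhood of $S$ in $Z(\C)$ into $B(\C)$. By transversality, $\varphi(S)$ is the image of an embedding of $M$ as close to the inclusion as we wish. In particular we may assume that $\varphi(S)\cap\varphi'(S')=\varnothing$.

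By \eqref{eq-alg}, Theorem~\ref{th-germ} applies to the disjoint union of the two germs. Let $(Z_\nu,\varphi_\nu,S_\nu)$ and $j_\nu$ be as in that theorem. Uniform convergence of holomorphic maps implies $\CC^\infty$ convergence on compact sets. So for large $\nu$, the map $\varphi_\nu\circ j_\nu$ embeds a fixed invariant neighborhood $\NN_1$ of $S$ with $\NN_1\cap Z(\R)=S$. Also
\[
M_\nu=\varphi_\nu(j_\nu(S))\subseteq X
\]
tends to $\varphi(S)$ in the $\CC^\infty$ topology. A point of $\NN_1$ that is mapped into $X$ has the same image as its conjugate, so it is real and lies in $S$. By Theorem~\ref{th-germ}(ii), for large $\nu$ we therefore have
\[
\varphi_\nu^{-1}(X)=j_\nu(S)\sqcup S'_\nu,
\]
where $S'_\nu$ has no real point and $\varphi_\nu(S'_\nu)\cap M_\nu=\varnothing$. If $S'$ is empty, so is $S'_\nu$.

The morphism $\varphi_\nu$ is finite, and its fiber over each point of $M_\nu$ is a single reduced real point. By Nakayama's lemma it is a closed immersion over a Zariski neighborhood of $M_\nu$. Let $Y$ be its scheme-theoretic image. Let $Y^\circ\subseteq Y$ be the open subscheme on which $Y$ is smooth of dimension $n-c$ and over which $Z_\nu\to Y$ is an isomorphism. Then $M_\nu\subseteq Y^\circ(\R)$. Each real point of $Y^\circ$ lifts to a real point of $Z_\nu$, and so lies in $M_\nu$. Hence $M_\nu=Y^\circ(\R)$ is a nonsingular Zariski locally closed subvariety of $X$. If $S'_\nu=\varnothing$, then $M_\nu=Y(\R)$ is Zariski closed.
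\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Sufficiently close embeddings are isotopic, so (a) implies (b). Suppose that $M$ is isotopic to a nonsingular Zariski closed subvariety $M'$. The Zariski closure of $M'$ in $B$ is smooth along its real locus $M'$, so it defines a complete germ. Its normal bundle along $M'$ is the complexification of the normal bundle of $M'$ in $X$. The class of this germ is therefore $\mu(M')=\mu(M)$, and (c) follows from \eqref{eq-alg}. Lemma~\ref{lem-subm}, with the empty germ, shows that (c) implies (a).

Now drop the compactness of $X$, and let $M'$ be as before. Realize $X$ as a Zariski open subset of $V(\R)$ with $V$ smooth and projective. Resolve the singularities of the closure of $M'$ by blowups of $V$ with centers over its singular locus \cite{Hi}. These blowups do not change $X$. The real locus of the strict transform is a manifold in which $M'$ is open and closed. The rest of it lies in a nowhere dense closed subscheme of the strict transform, and so is empty. Thus $M'$ is Zariski closed in a compact nonsingular variety containing $X$ as a Zariski open subset. The compact case, applied to this variety, gives (a).
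\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-cell}]
It is enough to show that Gysin classes of smooth projective $\R$-schemes generate $\MR^*(V(\C))$. The forgetful map $\MR^{-k}(\mathrm{point})\to MU_{2k}$ is an isomorphism \cite{Ar,HK}. The ring $MU_*$ is generated by projective spaces and Milnor hypersurfaces, which are defined over $\R$.

Write $V$ as an increasing union of open subschemes $V_j$, where each $C_j=V_j\setminus V_{j-1}$ is an affine space. If a class vanishes on $V_{j-1}(\C)$, then by the Gysin sequence its restriction to $V_j(\C)$ is pushed forward from $\MR^*(C_j(\C))=\MR^*(\mathrm{point})$. Subtracting the corresponding multiple of the class of a resolution of the closure of $C_j$, we get a class that vanishes on $V_j(\C)$. Induction on $j$ finishes the proof.
\end{proof}

Restriction to fixed points, followed by Poincar\'e duality, gives a homomorphism
\[
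\Phi\colon\MR^c(X)\to\NF_{n-c}(X)
\]
to unoriented bordism. It sends $\mu(M)$ to the class of $M\hookrightarrow X$. It sends the class of a morphism $Z\to V$ to the class of $Z(\R)\to X$.

\begin{lemma}\label{lem-fixed}
The group $\MR^c(X)$ is finitely generated, and $\ker\Phi=\MR^c_\fr(X;X)$. This kernel is zero if $n<2c$. If $n=2c$ and $X$ is connected, it is generated by the transfer of the class of a point in $MU^{2c}(X)$.
\end{lemma}

\begin{proof}
Clearly $\Phi$ vanishes on $\MR^c_\fr(X;X)$. If $\Phi(\alpha)=0$, then $\alpha$ has a representative whose restriction to the fixed set is null-homotopic in $MO(N+c)$. Extending the null-homotopy equivariantly shows that $\alpha\in\MR^c_\fr(X;X)$.

The geometric fixed point spectrum of $\MR$ is $MO$, cf.\ \cite{HK}. So the isotropy separation sequence gives an exact sequence
\[
[X_+,\,((\C^c)^+\wedge\MR)_{hG}]\longrightarrow\MR^c(X)\xrightarrow{\ \Phi\ }\NF_{n-c}(X),
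\]
whose first term is a group of ordinary stable homotopy classes. The homotopy orbit spectrum here is $(2c-1)$-connected and has finitely generated homotopy groups, since the same is true of $\Sigma^{2c}MU$. Its homotopy group in degree $2c$ is a quotient of $\pi_{2c}(\Sigma^{2c}MU)=\Z$. The remaining assertions follow from the Atiyah--Hirzebruch spectral sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-model}]
Let $X_0$ be a compact smooth manifold. The finite generation in Lemma~\ref{lem-fixed} is a topological statement, and its proof applies to $X_0$. So there are finitely many compact submanifolds $M_1,\dots,M_k$ of positive codimension with the following property: for every compact submanifold $M$ of positive codimension, $\mu(M)$ is an integer combination of the $\mu(M_i)$. Small isotopies put the $M_i$ in general position.

By the relative Nash theorem of Akbulut and King \cite{AK81}, a compact manifold with finitely many compact submanifolds in general position is diffeomorphic to a nonsingular real algebraic variety, in such a way that the submanifolds become nonsingular Zariski closed subvarieties. Let $X$ be such a model of $(X_0;M_1,\dots,M_k)$. By Theorem~\ref{th-main}, the classes $\mu(M_i)$ are algebraic on $X$. Hence every $\mu(M)$ is algebraic, and Theorem~\ref{th-main} applies again.
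\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-middle}]
For $\alpha\in\MR^c(X)$, let $\deg\alpha\in\Z$ be the value on $[X]$ of the underlying class in $H^{2c}(X;\Z)$. The degree of the class of $Z\to V$ is the intersection number of $Z(\C)$ and $X$. If $E$ is the normal bundle of $M$, then $E\otimes\C=E\oplus E$ as a real bundle, and so $\deg\mu(M)=\pm e(M)$. The transfer of the class of a point has degree $1+(-1)^c=2$. By Lemma~\ref{lem-fixed}, the map $(\Phi,\deg)$ is therefore injective on $\MR^c(X)$.

The group $\NF_c(X)$ has exponent $2$. So (b) implies that $\mu(M)$ is, up to sign, the class of $Z\to V$, and (a) follows from Theorem~\ref{th-main}. If (a) holds, take for $Z$ a resolution of the closure in $V$ of a nonsingular Zariski closed subvariety isotopic to $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-weak}]
Assume (a). Condition (b) is preserved by ambient isotopies, so we may assume that $M$ is a nonsingular Zariski locally closed subvariety. Let $Y$ be its closure in $V$, and let $\varphi\colon Z\to Y$ be a resolution that is an isomorphism over the smooth locus. Since $M$ is open and closed in $Y(\R)$, we have $\varphi^{-1}(X)=M\sqcup S'$, where $S'$ is compact and lies over $X\setminus M$.

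The real points of $S'$ form an open subset of $Z(\R)$ contained in a nowhere dense closed subscheme of $Z$. As $Z$ is smooth, there are no such points. The contribution of $S'$ to $\varphi_*(1)|_X$ therefore lies in $\MR^c_\fr(X;X\setminus M)$. The contribution of $M$ is $\mu(M)$. This proves (b).

Assume (b). Choose $\gamma\in\MR^c_\fr(X;X\setminus M)$ such that $\mu(M)+\gamma$ is algebraic. The class $\gamma$ has a presentation whose domain lies in $(X\setminus M)\times(\C^N\setminus\R^N)$. By Lemma~\ref{lem-realize}, with $B_0=B$, it is the class of a germ $(Z',\varphi',S')$ such that $S'$ has no real point and $\varphi'(S')\cap M=\varnothing$. Now Lemma~\ref{lem-subm} gives (a).
\end{proof}

The last two proofs use the following result of Kucharz \cite[Theorem~1.2]{Ku14}. Let $h\colon X\to\SB^p$ be a smooth map with a regular value $y$. If $h^{-1}(y)$ admits a weak algebraic approximation in $X$, then $h$ lies in the closure of $\RC_0(X,\SB^p)$.

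\begin{proof}[Proof of Theorem~\ref{th-nice}]
Let $h\in\GC(X,\SB^p)$, with $y$ as in the definition. Write $h^*(\theta_p)$ as the sum of an algebraic class and a class $\gamma\in\MR^p_\fr(X;X\setminus h^{-1}(y))$. The zero set of a suitable representative of $\gamma$ projects to a compact set $C\subseteq X$ with $y\notin h(C)$. For $(h',y')$ close to $(h,y)$, the map $h'$ is homotopic to $h$ and $y'\notin h'(C)$. So the defining condition also holds for $(h',y')$, and $\GC(X,\SB^p)$ is open.

Take $h'$ smooth and $y'$ a regular value. Then $\mu(h'^{-1}(y'))=h'^*(\theta_p)$. By Theorem~\ref{th-weak}, the fiber admits a weak algebraic approximation. By Kucharz's result, $h'$ lies in the closure of $\RC_0(X,\SB^p)$, and hence so does $h$.

Finally, let $h$ be nice. Then $h$ is regular off a Zariski closed set $F$ with $h(F)\ne\SB^p$. By Sard's theorem, $h|_{X\setminus F}$ has a regular value $y\notin h(F)$. The fiber $M=h^{-1}(y)$ is a compact nonsingular Zariski locally closed subvariety with $\mu(M)=h^*(\theta_p)$. By Theorem~\ref{th-weak}, $h$ belongs to $\GC(X,\SB^p)$.
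\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-nice}]
Let $X$ be the model given by Theorem~\ref{th-model}. Every regular fiber of a smooth map $X\to\SB^p$ admits an algebraic approximation, so Kucharz's result applies to all smooth maps. These are dense in $\CC(X,\SB^p)$.
\end{proof}

\end{document}
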